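# Cohen–Macaulay completions of gap-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every gap-free graph is an induced subgraph of a gap-free graph with the same independence number whose edge ideal is Cohen–Macaulay, and even level, over every field. The same holds for graphs whose edge ideal has a linear resolution for the first $k$ steps. The resulting rings have regularity equal to their dimension, which answers a question of Constantinescu, Kahle and Varbaro in all characteristics at once. As a further consequence, the Menger compactum of every dimension is the boundary of a hyperbolic right-angled Coxeter group.

## 1. Introduction

A recurring theme of combinatorial commutative algebra is that linear syzygies restrict the rest of a resolution. Let $G$ be a finite simple graph, $S$ the polynomial ring on its vertices over a field $K$, and $I(G)\subseteq S$ its edge ideal. Fröberg [15] showed that $I(G)$ has a linear resolution exactly when the complement of $G$ is chordal. If only the first syzygies are required to be linear, one obtains the *gap-free* graphs, in which any two disjoint edges are joined by a third.

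D'Alì [7] proved that the toric ideal of a gap-free graph has a squarefree initial ideal, so its toric ring is always Cohen–Macaulay. The ring $S/I(G)$ is harder to understand. Its regularity determines that of all powers of $I(G)$, by Dupont García's solution [12] of the Nevo–Peeva conjecture. The following is known about this regularity.

- It is at most logarithmic in the number of vertices (Dao, Huneke and Schweig [8]).
- It is unbounded, even if the resolution is linear for any prescribed number of steps (Constantinescu, Kahle and Varbaro [5, 6], building on Januszkiewicz and Świątkowski [17] and Osajda [20]).
- It is at most $4$ if $S/I(G)$ is Gorenstein [5], and at most doubly logarithmic if $S/I(G)$ is Cohen–Macaulay [6].

Constantinescu, Kahle and Varbaro asked whether the Cohen–Macaulay case also admits a bound independent of the number of vertices [6, Question 4.4].

Our main goal is to show that the Cohen–Macaulay property imposes no restriction on induced subgraphs. Every $k$-step linear graph is an induced subgraph of a $k$-step linear graph with the same independence number $r$ whose edge ideal defines a level ring of regularity $r$ over every field (Corollary 3.7). The question thus has a negative answer for every $k$ and every field.

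This follows from an embedding theorem for flag complexes without short induced cycles (Theorem 3.6). For gap-free graphs that theorem also controls homotopy groups, and we deduce that the Menger compactum $\mu^d$ is the boundary of a hyperbolic group for every $d\ge1$ (Theorem 3.8). This was known for $d\le3$; see Dranishnikov [11] and Dymara and Osajda [13]. The latter use Coxeter groups whose nerve is a flag sphere without induced squares, and such spheres do not exist in dimension $d\ge4$. To our knowledge the cases $d\ge 4$ were open.

The difficulty is that filling a cycle without creating short induced cycles produces new homology, which must be filled in turn. We stop this regress by counting. Many copies of one filling are made to share the part that carries their new homology, until there are more copies than classes to be killed. The copies are then used to kill one another's classes. The self-reference is reminiscent of Higman's group and of the Kan–Thurston construction [19], and the sharing relies on Otto's groups without short coset cycles [21].

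## 2. Notation and known facts

Complexes are finite and simplicial, except in the proof of Theorem 3.8. The empty set is a face. A subcomplex is *full* if it is induced by its vertices, and $X-\sigma$ is the full subcomplex on the vertices not in $\sigma$. Homology has integer coefficients. We call $X$ *$c$-acyclic* if $\tilde H_i(X)=0$ for $i\le c$; thus $(-1)$-acyclic means that $X$ has a vertex.

A complex is *$\ell$-large* if it is flag and has no induced cycle of length $j$ with $4\le j<\ell$. This property passes to full subcomplexes, links and cones. A graph $G$ is *$k$-step linear* if $\operatorname{Tor}_i^S(I(G),K)_j=0$ for $i\le k$ and $j\ne i+2$. Recall that $I(G)$ is the Stanley–Reisner ideal of the independence complex of $G$.

**Proposition 2.1** ([14, Theorem 2.1]). *A graph is $k$-step linear if and only if its independence complex is $(k+4)$-large. Gap-free graphs are the case $k=1$.*

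From now on we fix $\ell\ge5$ and write *large* for $\ell$-large.

**Definition 2.2.** A full subcomplex $A$ of $X$ is *convex* if the following holds: whenever a path of length at most $\ell-3$ has its ends in $A$ and its other vertices outside $A$, its ends are equal or adjacent.

Faces and unions of connected components are convex. The next lemma is standard; compare [18].

**Lemma 2.3.**

1. *If $A$ is convex in $B$ and $B$ is convex in $X$, then $A$ is convex in $X$.*
2. *If $A$ is convex in $B$, then the cone $v*A$ is convex in $v*B$.*
3. *Let $X$ and $B$ be large, and let $A=X\cap B$ be full in $X$ and convex in $B$. Then $X\cup B$ is large and $X$ is convex in it.*

*Proof.* For (1), replace each excursion of a path outside $B$ by an edge or a vertex. Part (2) holds because $v$ is adjacent to all other vertices.

In (3) no edge joins $X\setminus A$ to $B\setminus A$. Hence the union is flag and $X$ is convex. An induced cycle of length less than $\ell$ would have to meet both of these sets. It would then contain an arc of length at most $\ell-3$, with interior in $B\setminus A$ and with distinct nonadjacent ends in $A$. This is impossible. ∎

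If a group $\Gamma$ is generated by $s_1,\dots,s_m$ and $\alpha\subseteq\{1,\dots,m\}$, put $\Gamma_\alpha=\langle s_i: i\in\alpha\rangle$. By a *coset* we mean a set $g\Gamma_\alpha$. The following result is due to Otto [21], and closely related groups appear in [17, 18]. To keep the paper self-contained we give a proof, using the composition law for rooted trees familiar from Butcher series.

**Proposition 2.4.** *For all $m$ and $N\ge 3$ there is a finite group $\Gamma$, generated by involutions $s_1,\dots,s_m$, such that:*

- (a) *there is a homomorphism $\Gamma\to(\mathbb Z/2)^m$ taking the $s_i$ to a basis;*
- (b) *$\Gamma_\alpha\cap\Gamma_\beta=\Gamma_{\alpha\cap\beta}$ for all $\alpha,\beta$;*
- (c) *if $3\le n\le N$ and $C_t$, $t\in\mathbb Z/n$, are cosets with $C_t\cap C_{t+1}\neq\emptyset$ for all $t$, then $C_{t-1}\cap C_t\cap C_{t+1}\ne\emptyset$ for some $t$.*

*Proof.* Consider rooted trees with vertices coloured by $1,\dots,m$. Call such a tree *admissible* if each subtree using $j$ colours has at most $N^{j-1}$ vertices. There are finitely many admissible trees, and adjacent vertices in them have different colours.

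For a word $w$ in the colours, let $\langle T,w\rangle\in\mathbb F_2$ count the colour-preserving maps from the vertices of $T$ to the positions of $w$ that put every child before its parent. A *trunk* of $T$ is the empty tree or a subtree containing the root. Then
$$\langle T,ww'\rangle=\sum_{T'}\langle T',w'\rangle\prod_B\langle B,w\rangle,\tag{1}$$
where $T'$ runs over the trunks and $B$ over the components of $T\setminus T'$.

Identify words having the same values on all admissible trees. By (1) this is a congruence, and it identifies $ii$ with the empty word. The quotient is a finite group $\Gamma$, and the one-vertex trees give (a). Erasing the letters outside $\alpha$ keeps the values of the trees coloured within $\alpha$ and makes the other values zero. This defines retractions $p_\alpha:\Gamma\to\Gamma_\alpha$ with $p_\alpha p_\beta=p_{\alpha\cap\beta}$, which gives (b).

An *$(\alpha,\beta)$-tree* is an admissible tree whose root has colour outside $\beta$ and in which some vertex has colour outside $\alpha$. We claim that *if all $(\alpha,\beta)$-trees vanish on $g$, then $g\in\Gamma_\alpha\Gamma_\beta$.*

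By (1), the hypothesis is preserved under left multiplication by $\Gamma_\alpha$ and right multiplication by $\Gamma_\beta$. Replacing $g$ by $p_\alpha(g)^{-1}g$, and the result by $g\,p_\beta(g)^{-1}$, we may assume $p_\alpha(g)=p_\beta(g)=1$. If $g\ne1$, choose a smallest admissible $T$ with $\langle T,g\rangle\ne0$. It has a colour outside $\alpha$ and a colour outside $\beta$. Moving the root across an edge changes $\langle T,g\rangle$ by the product of the values of the two sides of that edge, which is zero by minimality. So $T$ can be rerooted to an $(\alpha,\beta)$-tree with nonzero value. This contradiction proves the claim.

For (c), let $C_t$ be a coset of $\Gamma_{\alpha_t}$. Pick $x_t\in C_t\cap C_{t+1}$ and put $g_t=x_{t-1}^{-1}x_t\in\Gamma_{\alpha_t}$, so that $g_1\cdots g_n=1$. Suppose that some $g_t$ equals $ab$ with $a\in\Gamma_{\alpha_{t-1}}$ and $b\in\Gamma_{\alpha_{t+1}}$. Applying $p_{\alpha_t}$, we may assume $a,b\in\Gamma_{\alpha_t}$. Then $x_{t-1}a\in C_{t-1}\cap C_t\cap C_{t+1}$, as required.

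Otherwise, choose for each $t$ a smallest $(\alpha_{t-1},\alpha_{t+1})$-tree $T_t$ with $\langle T_t,g_t\rangle=1$. It is coloured within $\alpha_t$. Let $r_t$ be its root and $q_t$ a vertex with colour outside $\alpha_{t-1}$. Form a tree $T$ by making $r_t$ a child of $q_{t+1}$ for $1\le t<n$.

If a subtree of $T$ with $j$ colours meets several $T_t$, its part in each $T_t$ has fewer than $j$ colours, because the subtree contains $r_{t-1}$ or $q_{t+1}$. It therefore has at most $nN^{j-2}\le N^{j-1}$ vertices. So $T$ is admissible.

Represent $g_t$ by a word $w_t$ in $\alpha_t$, and consider a map counted by $\langle T,w_1\cdots w_n\rangle$. It puts $q_1,r_1,q_2,\dots,r_n$ in weakly increasing positions. Neither $r_{t-1}$ nor $q_{t+1}$ can lie in $w_t$. Induction from the two ends shows that $q_t$ and $r_t$ both lie in $w_t$. The count therefore factors over $t$. Its $t$-th factor is the part of the sum (1) for $\langle T_t,(w_1\cdots w_{t-1})w_t\rangle$ given by trunks containing $q_t$. By minimality only the trunk $T_t$ contributes. Hence $\langle T,g_1\cdots g_n\rangle=1$, contradicting $g_1\cdots g_n=1$. ∎

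By (b), a nonempty intersection of cosets is a coset. The case $n=3$ of (c) and induction then show that pairwise intersecting cosets have a common element.

## 3. Results

**Definition 3.1.** A complex $X$ of dimension at most $d$ is *$d$-sturdy* if $X-\sigma$ is $(d-1)$-acyclic for every face $\sigma$, including the empty face. When $\ell=5$ and $d\ge2$ we also require every $X-\sigma$ to be simply connected.

We shall prove the following statement by induction on $d\geq 0$:

$(\mathrm E_d)$ *Every large complex of dimension at most $d$ is a convex subcomplex of a large $d$-sturdy complex.*

We begin with a variant of the basic construction for reflection groups [9]. Let $P$ be large, and let $\sigma_1,\dots,\sigma_m$ be a list of faces of $P$, with repetitions allowed. Take $\Gamma$ from Proposition 2.4 with $N=\ell$, and put $\alpha(v)=\{i:v\in\sigma_i\}$. The *amalgam* $U$ has vertices $gv=(v,g\Gamma_{\alpha(v)})$ and faces $g\tau=\{gv:v\in\tau\}$, where $g\in\Gamma$ and $\tau\in P$. It projects onto $P$, and each $gP$ is a full subcomplex isomorphic to $P$. A vertex $(v,C)$ lies in $gP$ exactly when $g\in C$.

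**Lemma 3.2.** *The amalgam $U$ is large, and each $gP$ is convex in it.*

*Proof.* For $g\ne h$, the intersection $gP\cap hP$ is a face. Indeed, by (b) there is a least $\alpha$ with $g^{-1}h\in\Gamma_\alpha$, and for $i\in\alpha$ the intersection lies in $g\sigma_i$. The cosets of the vertices of a clique meet pairwise, so they have a common element. The clique thus lies in one copy of $P$, and $U$ is flag.

Suppose that $gP$ is not convex, and take a shortest path witnessing this. It is induced. Cut it into the least possible number $n$ of subpaths, each lying in one copy of $P$, with successive ends $y_0,\dots,y_n$. Since $y_0$ and $y_n$ are nonadjacent, $gP$ is the only copy containing both. In particular $n\ge2$.

By (c), three cyclically consecutive $y_t$ lie in one copy $hP$. If they include $y_0$ and $y_n$, then $h=g$ and an interior vertex lies in $gP$, which is absurd. So they bound two consecutive subpaths. Each of these lies in $hP$: if it lies in a different copy, then its ends are adjacent and it is a single edge. The two subpaths can be merged, contradicting the choice of $n$.

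Finally, consider an induced cycle of length at least $4$ and less than $\ell$. By (c), three consecutive vertices lie in some $gP$. The complementary arc is an induced path of length at most $\ell-3$ with ends in $gP$, so by convexity it lies in $gP$. This contradicts the largeness of $P$. ∎

**Lemma 3.3** (Filling). *Let $d\ge1$, and let $E$ be large of dimension at most $d-1$. Then $E$ is convex in a large complex $M$ of dimension at most $d$ such that, for every face $\sigma$ of $E$, the map*
$$\tilde H_{d-1}(E-\sigma)\to\tilde H_{d-1}(M-\sigma)$$
*is zero. If $\ell=5$ and $d=2$, we can also make every loop of $E-\sigma$ null-homotopic in $M-\sigma$.*

*Proof.* Let $U$ be the amalgam of the cone $a*E$ along the list of all $(d-1)$-faces of $E$. Obtain $M$ from $U$ by deleting the apex of the copy indexed by $1$, and identify $E$ with the base of that copy. By Lemma 3.2, $M$ is large and $E$ is convex in it.

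Let $\varepsilon$ be the character of $\Gamma$ with $\varepsilon(s_i)=-1$ for all $i$, and let $z$ be a reduced $(d-1)$-cycle of $E-\sigma$. Since $gs_i\sigma_i=g\sigma_i$, we have $\sum_g\varepsilon(g)\,gz=0$. For $g\neq1$, the cycle $gz$ bounds in the cone $g(a*(E-\sigma))$, which lies in $M-\sigma$. Hence $z$ bounds in $M-\sigma$.

If $\ell=5$ and $d=2$ we use discs instead. Given an induced cycle $c_1,\dots,c_n$ of $E$, necessarily with $n\ge5$, take a new cycle $x_1,\dots,x_n$. Join $x_i$ to $c_i$, to $c_{i+1}$, and to a new centre. The clique complex of this graph is a $5$-large disc with convex boundary. Attach one such disc to each induced cycle of $E$, using Lemma 2.3. Every loop of $E-\sigma$ is a product of conjugates of induced cycles of $E-\sigma$, so it becomes null-homotopic. ∎

We have no control over the homology of $M$ itself. The next lemma moves that homology away from $M$.

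**Lemma 3.4** (Collar). *Let $d\geq1$ and assume $(\mathrm E_{d-1})$. Let $M$ be large of dimension at most $d$, and let $F$ be a nonempty full subcomplex. Then $M$ is convex in a large complex $P$ of dimension at most $d$ having a full subcomplex $P^\circ$ such that:*

1. *$P^\circ\cap M=F$, and every path from $M\setminus F$ to $P^\circ\setminus F$ that avoids $F$ has length at least $\ell$;*
2. *for every face $\sigma$ of $P$, the complex $P-\sigma$ arises from $P^\circ-\sigma$ by successively attaching cones over $(d-2)$-acyclic subcomplexes;*
3. *every face of $P^\circ$ of dimension at most $d-1$ lies in a $(d-1)$-face of $P^\circ$.*

*Proof.* We enlarge $M$ while keeping track of a full subcomplex $Z$, initially equal to $M$. To *treat* a vertex $v$ of $Z$, let $L$ be its link in $Z$, and embed $L$ convexly in a large $(d-1)$-sturdy complex $B_v$. Glue $v*B_v$ to the current complex along $v*L$. Then add the new vertices to $Z$ and remove $v$ from $Z$. By Lemma 2.3, the current complex stays large and $M$ stays convex.

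Let layer $0$ consist of the vertices of $M\setminus F$. For $j=1,\dots,\ell$, treat all vertices of layer $j-1$, and call the vertices so created layer $j$. An edge avoiding $F$ joins equal or consecutive layers. Let $P$ be the final complex and $P^\circ$ the final $Z$. Then (1) holds.

No vertex created after the treatment of $v$ is adjacent to $v$. Thus $P$ is recovered from $P^\circ$ by attaching the cones $v*B_v$ in reverse order of treatment. In $P-\sigma$ such a cone is either absent or a cone over $B_v-\sigma$. Since $B_v$ is full, $\sigma$ meets it in a face, and (2) follows.

To obtain (3), glue a new $(d-1)$-simplex along each face of $P^\circ$ of smaller dimension, and include these simplices in $P^\circ$. This does not affect (1) or (2). ∎

Call a complex *ordered* if each face carries a total order, compatibly with inclusions. The last lemma reduces the homology of any complex to one standard piece for each face.

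**Lemma 3.5** (Blocks). *Let $d\ge1$ and assume $(\mathrm E_{d-1})$. To each large ordered complex $Y$ of dimension at most $d$ one can associate a large complex $D(Y)$, compatibly with order-preserving isomorphisms, so that:*

1. *$Y$ is convex in $D(Y)$, and $\dim D(Y)\le\max\{d-1,\dim Y\}$;*
2. *if $Y'$ is full in $Y$, then $D(Y')$ is full in $D(Y)$ and meets $Y$ in $Y'$, and no vertex of $D(Y')\setminus Y'$ has a neighbour in $Y\setminus Y'$;*
3. *$D(\tau)$ is $(d-1)$-sturdy for each face $\tau$ of dimension at most $d-1$;*
4. *for every face $\sigma$ of $D(Y)$, the complex $D(Y)-\sigma$ is $(d-2)$-acyclic, and its group $\tilde H_{d-1}$ is generated by the images of the groups $\tilde H_{d-1}(D(\tau)-\sigma)$, with $\tau$ as in (3). If $d\ge2$, the same generation statement holds for $\pi_1$.*

*Proof.* Fix a large $(d-1)$-sturdy complex $O=D(\emptyset)$, and start from $Y\sqcup O$. For $j=0,\dots,d-1$ and each $j$-face $\tau$, consider the subcomplex
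$$\tau\cup\bigcup_{\tau'\subsetneq\tau}D(\tau').$$
It has dimension at most $d-1$. The order on $\tau$ identifies it with a model depending only on $j$. Choose once and for all a convex embedding of this model in a large $(d-1)$-sturdy complex, and glue in a copy $D(\tau)$ of that complex.

Every edge created at this step contains a new vertex of $D(\tau)$. It follows inductively that the gluing always takes place along a full subcomplex, and that (2) holds. Lemma 2.3 gives largeness and (1), and (3) holds by construction.

We have $D(\tau)\cap D(\tau')=D(\tau\cap\tau')$. So the complexes $D(\tau)-\sigma$ form a family of $(d-2)$-acyclic complexes closed under intersection. Induction on the number of members, using the Mayer–Vietoris sequence, gives the homological part of (4) for their union. Van Kampen's theorem gives the statement about $\pi_1$. Finally, $D(Y)-\sigma$ is obtained from this union by attaching $d$-faces of $Y$, which preserves these conclusions. ∎

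**Theorem 3.6.** *For every $\ell\ge5$ and $d\ge0$, every $\ell$-large complex $A$ of dimension at most $d$ is a convex subcomplex of an $\ell$-large $d$-sturdy complex.*

*Proof.* For $d=0$, add two isolated vertices. Let $d\ge1$ and assume $(\mathrm E_{d-1})$. By gluing on simplices, we may assume that every face of $A$ of dimension at most $d-1$ lies in a $(d-1)$-face.

*Step 1: one piece.* Let $F$ be a large $(d-1)$-sturdy complex and $\Delta$ a $(d-1)$-simplex, each with totally ordered vertices. Put $E=D(\Delta\sqcup F)$. For every face $\sigma$ of $E$, both $E-\sigma$ and $F-\sigma$ are $(d-2)$-acyclic.

Take $M\supseteq E$ from Lemma 3.3, and then $P\supseteq P^\circ$ from Lemma 3.4 applied to $F\subseteq M$. Then $E$ is convex in $P$, we have $P^\circ\cap E=F$, and $P^\circ\cup E$ is full in $P$. Extend the order on $F$ to all vertices of $P$.

*Step 2: more pieces than faces.* Let $f$ and $f_A$ be the numbers of $(d-1)$-faces of $P^\circ$ and of $A$. Choose $t$ with $2^t\ge2(f+f_A)$. Form the amalgam of $P$ along the list in which each $(d-1)$-face of $P^\circ$ occurs $t$ times.

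Take two disjoint copies $U_1,U_2$ of this amalgam. The copies $gP$ in $U_1$ and $U_2$ will be called *slots*. Let $Y_i\subseteq U_i$ be the preimage of $P^\circ$. It is a full subcomplex, ordered through the projection to $P$, and distinct slots of $U_i$ meet only in $Y_i$. Order $A$ arbitrarily and put
$$Y=Y_1\sqcup Y_2\sqcup A,\qquad D=D(Y).$$

By Proposition 2.4(a), each $(d-1)$-face of $Y_i$ belongs to at least $2^t$ slots, and $|\Gamma|\ge2^t$. Hence $Y_i\sqcup A$ has at most
$$f|\Gamma|/2^t+f_A\le|\Gamma|/2$$
faces of dimension $d-1$, whereas each $U_i$ has $|\Gamma|$ slots. We can therefore assign to each slot $s$ a $(d-1)$-face $\tau_s$ of $Y$ so that:

- if $s$ is a slot of $U_i$, then $\tau_s$ does not lie in $Y_i$;
- every $(d-1)$-face of $Y$ is assigned to at least two slots.

Let $P_s^\circ$ and $F_s$ be the copies of $P^\circ$ and $F$ in the slot $s$. The subcomplex $\tau_s\sqcup F_s$ is full in $Y$, so $E_s=D(\tau_s\sqcup F_s)$ is a copy of $E$ in $D$. By Lemma 3.5(2), $P_s^\circ\cup E_s$ is a full subcomplex of $D$, identified with $P^\circ\cup E$.

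Define $W$ by gluing to $D$, for each slot $s$, a copy $P_s$ of $P$ along $P_s^\circ\cup E_s$. Write $J_s$ for the set of vertices of $P_s$ outside $D$. The complexes $D$ and $P_s$ are full in $W$, no edge joins two different sets $J_s$, and $\dim W\le d$.

*Step 3: $W$ is large and $A$ is convex in it.* We compare $W$ with an auxiliary complex $R$. First glue $D$ to $U_1\sqcup U_2\sqcup A$ along $Y$. Then, for each slot $s$, glue on a further copy $P_s'$ of $P$ along $E_s$ only. By Lemmas 3.2 and 2.3, the result $R$ is large and $A$ is convex in it. There is a simplicial map $R\to W$ that is the identity on $D$ and takes both the slot $s$ and $P'_s$ isomorphically onto $P_s$.

Let $H$ be a subgraph of $W$ that is a complete graph, or a path or cycle of length less than $\ell$. We claim that $H$ lifts to $R$. Lift the part of $H$ in $D$ by the identity, and consider a component $C$ of the part of $H$ in some $J_s$. By Lemma 3.4(1), the edges of $H$ cannot join $C$ both to $E_s\setminus F_s$ and to $P^\circ_s\setminus F_s$. So either all edges of $H$ leaving $C$ end in $P_s^\circ$, or they all end in $E_s$. Lift $C$ to the slot $s$ in the first case and to $P_s'$ in the second. This proves the claim.

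A clique of $W$ thus lifts to a face of $R$, so $W$ is flag. An induced cycle of length less than $\ell$ lifts to an induced cycle, so $W$ is large. A path violating the convexity of $A$ in $W$ would lift to one violating it in $R$.

*Step 4: $W$ is sturdy.* Let $\sigma$ be a face of $W$. It meets $D$ and each $P_s$ in a face. By Lemma 3.4(2),
$$H_i(P_s-\sigma,\,P_s^\circ-\sigma)=0\qquad(i\le d-1).$$
By excision and Step 1,
$$H_i\big((P_s^\circ\cup E_s)-\sigma,\,P_s^\circ-\sigma\big)=H_i(E_s-\sigma,\,F_s-\sigma)=0\qquad(i\le d-2).$$
The exact sequence of a triple now shows that, for $i\le d-1$,
$$H_i(W-\sigma,\,D-\sigma)=\bigoplus_sH_i\big(P_s-\sigma,\,(P_s^\circ\cup E_s)-\sigma\big)=0.$$
By Lemma 3.5(4), $W-\sigma$ is therefore $(d-2)$-acyclic, and $\tilde H_{d-1}(W-\sigma)$ is generated by the images of the groups $\tilde H_{d-1}(D(\tau)-\sigma)$. We may restrict to $(d-1)$-faces $\tau$ of $Y$, since every smaller face lies in one.

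Fix such a $\tau$. The face $\sigma$ meets at most one set $J_s$, so there is a slot $s$ with $\tau_s=\tau$ and $\sigma\cap J_s=\emptyset$. Let $M_s$ be the copy of $M$ in $P_s$. Then $\sigma$ meets $M_s$ in a face of $E_s$, and
$$D(\tau)-\sigma\ \subseteq\ E_s-\sigma\ \subseteq\ M_s-\sigma\ \subseteq\ W-\sigma.\tag{2}$$
The middle inclusion is zero on $\tilde H_{d-1}$ by Lemma 3.3. Hence $W-\sigma$ is $(d-1)$-acyclic.

It remains to treat the fundamental group when $\ell=5$ and $d\ge2$. The cones in Lemma 3.4(2) then have connected bases. So every path in $P_s-\sigma$ with ends in $P_s^\circ-\sigma$ can be deformed into $P_s^\circ-\sigma$, keeping its ends fixed. Moreover, $E_s-\sigma$ is connected and meets $P^\circ_s-\sigma$. It follows that $\pi_1(D-\sigma)\to\pi_1(W-\sigma)$ is onto.

Thus $\pi_1(W-\sigma)$ is generated by the images of the groups $\pi_1(D(\tau)-\sigma)$. For $d\ge3$ these groups are trivial by Lemma 3.5(3). For $d=2$ their images are trivial by (2) and the last part of Lemma 3.3. ∎

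We now return to edge ideals.

**Corollary 3.7.** *Let $k,r\ge1$, and let $G$ be a $k$-step linear graph with independence number at most $r$. Then $G$ is an induced subgraph of a $k$-step linear graph $G'$ with independence number $r$ such that, over every field, the quotient by $I(G')$ is Cohen–Macaulay and level, of dimension $r$ and regularity $r$.*

*Proof.* Put $d=r-1$ and $\ell=k+4$. By Proposition 2.1 and Theorem 3.6, the independence complex of $G$ is a full subcomplex of a large $d$-sturdy complex $L$. Let $G'$ be the complement of the $1$-skeleton of $L$. It is $k$-step linear and contains $G$ as an induced subgraph.

We claim that, if $\tau$ and $\sigma$ are disjoint and $\tau\cup\sigma\in L$, then
$$\tilde H_i(\operatorname{lk}\tau-\sigma)=0\qquad\text{for } i<d-|\tau|.\tag{3}$$
For $\tau=\emptyset$ this is sturdiness. For $\tau=\tau'\cup\{v\}$ it follows by induction from the exact sequence
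$$\tilde H_{i+1}(\operatorname{lk}\tau'-\sigma)\to\tilde H_i(\operatorname{lk}\tau-\sigma)\to\tilde H_i\big(\operatorname{lk}\tau'-(\sigma\cup\{v\})\big).$$

By (3) and Reisner's criterion, $L$ and all the complexes $L-v$ are Cohen–Macaulay of dimension $d$ over every field. That is, $L$ is doubly Cohen–Macaulay, and so its Stanley–Reisner ring is level [22, Section III.3].

The first map in the exact sequence is onto for $i=d-|\tau|$. Taking $\sigma=\emptyset$ and letting $\tau$ grow to a facet, we see that $\tilde H_d(L)$ surjects onto $\tilde H_{-1}(\{\emptyset\})=\mathbb Z$. Hochster's formula now gives regularity $d+1=r$ over every field. ∎

For the second application we use Bestvina's characterization [1]. A compact metric space is homeomorphic to $\mu^d$ if it is $d$-dimensional, $(d-1)$-connected and locally $(d-1)$-connected, and if any two maps of the $d$-ball into it can be approximated by maps with disjoint images. The argument below is in the spirit of Davis and Meier [10] and of Dymara and Osajda [13]; the new ingredient is the nerve.

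**Theorem 3.8.** *For every $d\ge1$ there is a hyperbolic right-angled Coxeter group whose boundary is homeomorphic to $\mu^d$.*

*Proof.* Let $L$ be a $5$-large $d$-sturdy complex. By the Hurewicz theorem every $L-\sigma$ is $(d-1)$-connected, and we have just seen that $H_d(L)\ne0$.

Let $\Lambda$ be the graph product of groups $\Lambda_v=(\mathbb Z/2)^2$ over the $1$-skeleton of $L$. For $\tau\in L$ put $\Lambda_\tau=\prod_{v\in\tau}\Lambda_v$. The group $\Lambda$ is the right-angled Coxeter group whose nerve is obtained from $L$ by doubling each vertex into an edge. That nerve is still $5$-large, so $\Lambda$ is hyperbolic by Moussong's theorem [9].

We use the normal form for graph products [16]. Each element is a reduced product of *syllables*, that is, nontrivial elements of the groups $\Lambda_v$, and this product is unique up to commutations. The number $|g|$ of syllables is a word length on $\Lambda$.

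Let $Z$ be the cone over the barycentric subdivision of $L$, and let $Z_v$ be the closed star of $v$ in that subdivision. Put $\Sigma=(\Lambda\times Z)/\!\sim$, where $(g,x)\sim(g',x)$ if $g^{-1}g'\in\Lambda_{\{v\,:\,x\in Z_v\}}$. This is the Davis realization of a right-angled building. It is a locally finite CAT(0) complex of dimension $d+1$ on which $\Lambda$ acts properly and cocompactly [9, Chapter 18]. The space $\overline\Sigma=\Sigma\cup\partial\Lambda$ is a compact absolute retract in which $\partial\Lambda$ is a Z-set [2]. By hyperbolicity, $\overline\Sigma$ has a metric in which the diameter of the chamber $gZ$ decays exponentially in $|g|$ [4].

*Dimension.* The action on $\Sigma$ gives $\operatorname{vcd}\Lambda\le d+1$. The group $\Lambda$ contains the right-angled Coxeter group with nerve $L$, which has virtual cohomological dimension $d+1$ because $H^d(L)\ne0$ [9, Corollary 8.5.5]. By the Bestvina–Mess formula [3], $\dim\partial\Lambda=\operatorname{vcd}\Lambda-1=d$.

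*Connectivity.* Give the three nontrivial elements of each $\Lambda_v$ the weights $1,2,3$. Let $h(g)$ be the total weight of the syllables of $g$, so that $|g|\le h(g)\le3|g|$. Let $\sigma(g)$ be the set of those $v$ for which some reduced expression of $g$ ends with the weight $3$ syllable of $\Lambda_v$. This set is a face of $L$. Each coset $g\Lambda_\tau$ has a unique element of greatest height $h$, and that element is $g$ exactly when $\tau\subseteq\sigma(g)$.

Let $\Sigma_n$ be the union of the chambers $gZ$ with $h(g)\ge n$. By the preceding observation, distinct chambers of height $n$ meet only inside $\Sigma_{n+1}$, and for $h(g)=n$ we have
$$gZ\cap\Sigma_{n+1}=g\bigcup_{v\notin\sigma(g)}Z_v\ \simeq\ L-\sigma(g).$$
This subcomplex is $(d-1)$-connected of dimension at most $d$, so the $d$-skeleton of $gZ$ retracts onto it. We obtain retractions $r_n:\Sigma_n^{(d)}\to\Sigma_{n+1}^{(d)}$ that move points only within chambers of height $n$.

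These displacements decay exponentially in $n$. Hence the compositions $r_n\circ\cdots\circ r_0$ converge uniformly to a map $r:\Sigma^{(d)}\to\partial\Lambda$. The displacement of $r$ on $\Sigma_n^{(d)}$ tends to zero with $n$, so $r$ extends continuously by the identity on $\partial\Lambda$.

Now let $i<d$ and consider a map $S^i\to\partial\Lambda$. Since $\overline\Sigma$ is a compact absolute retract, the map extends to an $(i+1)$-ball in $\overline\Sigma$, which can be taken small if the sphere is small. By the Z-set property, we may assume that the interior of the ball maps into $\Sigma$. Simplicial approximation on the open ball moves it into $\Sigma^{(d)}$. Points move only within chambers, so continuity at the boundary is preserved.

Composing with $r$ gives an extension in $\partial\Lambda$. A small ball lies in $\Sigma_n\cup\partial\Lambda$ for a large $n$, and therefore stays small under these operations. So $\partial\Lambda$ is $(d-1)$-connected and locally $(d-1)$-connected.

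*Disjoint balls.* The *depth* of a syllable of $g$ is the number of syllables that precede it in every reduced expression. Fix $n$. For $j=1,2$, define $\rho_j(g)$ by replacing each syllable of depth at least $n$ with the weight $j$ syllable at the same vertex.

The map $\rho_j$ preserves length and sends each coset $g\Lambda_v$ into a coset of $\Lambda_v$. It is thus $1$-Lipschitz and does not decrease Gromov products based at $1$, so it extends continuously to $\partial\Lambda$. It also leaves the first $n$ syllables of every reduced expression unchanged. Hence $\rho_j$ tends uniformly to the identity of $\partial\Lambda$ as $n\to\infty$.

Let $g_j\in\rho_j(\Lambda)$ for $j=1,2$, and write $g_j=cu_j$, where $c$ is their longest common prefix. Every syllable of $c$ has depth less than $n$, since otherwise its weight would be both $1$ and $2$. At most $d+1$ syllables of $c$ can be moved to the end, and every other syllable always precedes one of these. So $|c|\le n(d+1)$.

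In reducing $u_1^{-1}u_2$, at most $d+1$ pairs of initial syllables merge, and none cancel. The Gromov product of $g_1$ and $g_2$ is therefore at most $(n+1)(d+1)$. It follows that $\rho_1(\partial\Lambda)$ and $\rho_2(\partial\Lambda)$ are disjoint. Composing two given maps of the $d$-ball with $\rho_1$ and $\rho_2$, for large $n$, gives the required approximations. Bestvina's characterization completes the proof. ∎

**Remark 3.9.** Two natural strengthenings are false. In Corollary 3.7, "level" cannot be replaced by "Gorenstein" when $r\ge5$, by [5]. In Theorem 3.6, simple connectivity cannot be required when $\ell\ge6$ and $d\ge2$. Indeed, connected $6$-large complexes are aspherical [18], while $d$-sturdy complexes have nonzero $d$-th homology.

**Remark 3.10.** The construction makes no attempt to keep the number of vertices small. We do not know whether the doubly logarithmic bound of [6] for Cohen–Macaulay edge ideals has the right order of growth.
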